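\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Classification for arbitrary norms]{Classification of all positive solutions to the critical $p$-Laplace equation for arbitrary norms in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the positive solutions to the critical $p$-Laplace equation with Neumann condition, for the whole range of $p$, in any convex domain, for any norm and any concave weight. Nothing is assumed at infinity, and the norm need not be smooth, strictly convex or even. A solution exists only if the domain is a cone and the weight is homogeneous, and then it is an Aubin--Talenti bubble centered at a vertex. We also prove a Harnack inequality of Schoen type.
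\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the critical problem
\[
\mathcal P^*:=\qquad
\begin{cases}
-\dv\big(w\,H(\nabla u)^{p-1}\nabla H(\nabla u)\big)=w\,u^{p^*-1}&\text{in }\Omega\\
u>0&\text{in }\Omega\\
w\,H(\nabla u)^{p-1}\nabla H(\nabla u)\cdot\nu=0&\text{on }\partial\Omega .
\end{cases}
\]
Here $N\ge2$, $n\ge N$ is a real parameter, $1<p<n$ and $p^*=\frac{np}{n-p}$. The data are:
\begin{itemize}
\item a nonempty open convex set $\Omega\subseteq\R^N$;
\item a \emph{norm} $H$, meaning a convex, positively $1$-homogeneous function that is positive off the origin;
\item a weight $w>0$ such that $w^{1/(n-N)}$ is concave in $\Omega$ (as in \cite{CRS}), with $w\equiv1$ if $n=N$.
\end{itemize}
Let $d\mu=w\,dx$ on $\Omega$. A \emph{solution} is a positive function $u$, belonging to $W^{1,p}(\mu)$ on bounded subsets of $\Omega$, for which there is a measurable field $Z\in\partial(H^p/p)(\nabla u)$ with
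\[
\int_\Omega Z\cdot\nabla\varphi\,d\mu=\int_\Omega u^{p^*-1}\varphi\,d\mu\qquad\text{for all }\varphi\in C_c^\infty(\R^N).
\]
For differentiable $H$ this is the usual weak formulation.

Set $\|z\|=\sup\{-\xi\cdot z:H(\xi)\le1\}$. Call $x_0\in\overline\Omega$ a \emph{vertex} if $\Omega-x_0$ is a cone and $w(x_0+\cdot)$ is homogeneous of degree $n-N$. Every vertex carries the Aubin--Talenti solutions (see \cite{Ta,CFR})
\begin{equation}\label{bubble}
U_{\lambda,x_0}(x)=\left[\frac{\lambda^{\frac1{p-1}}\,n^{\frac1p}\big(\frac{n-p}{p-1}\big)^{\frac{p-1}p}}{\lambda^{\frac p{p-1}}+\|x-x_0\|^{\frac p{p-1}}}\right]^{\frac{n-p}p},\qquad\lambda>0.
\end{equation}

Consider first $\Omega=\R^N$, $n=N$ and the Euclidean norm. For $p=2$ there are no other solutions, by Caffarelli, Gidas and Spruck \cite{CGS}. For $p\neq2$ and $u\in\mathcal D^{1,p}(\R^N)$ the same was proved by moving planes in \cite{DMMS,V1} and by Sciunzi \cite{Sc}, who settled the range $2<p<N$. The energy assumption was removed under restrictions on $p$ or $u$ in \cite{CMR,Ou,V2,SW,CG}, and then in full by Zhang \cite{Zh}. Le \cite{Le} extended Zhang's theorem to $C^2$ uniformly convex norms in $\R^N$. He, Sun and Wang \cite{HSW} extended it to complete manifolds without boundary and with nonnegative Ricci curvature.

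Less is known when there is a boundary. Ciraolo, Figalli and Roncoroni \cite{CFR} classified the finite energy solutions in convex cones for $C^2$ uniformly convex norms; see \cite{Li} for finite energy solutions on manifolds with convex boundary. Without finite energy, Chen, Dai, Gui and Luo \cite{CDGL} treated convex cones for the Euclidean norm and $p>\frac{N+1}3$. We remove all these restrictions on the exponent, the energy, the norm and the convex domain.

\begin{theorem}\label{main}
Let $1<p<n$ and let $u$ be a solution to $\mathcal P^*$. Then there are a vertex $x_0$ and $\lambda>0$ such that $u=U_{\lambda,x_0}$. In particular, $\mathcal P^*$ is solvable if and only if $\Omega$ is a cone and $w$ is homogeneous of degree $n-N$ about its tip.
\end{theorem}

For $y\in\overline\Omega$ put $B_r(y)=\{x\in\overline\Omega:\|x-y\|<r\}$. By a solution in $B_r(y)$ we mean that the test functions are supported in $\{\|x-y\|<r\}$.

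\begin{theorem}\label{harnack}
There is $C=C(N,n,p,H)$ such that every solution in $B_{4R}(y)$ satisfies
\[
\Big(\sup_{B_R(y)}u\Big)\Big(\inf_{B_{4R}(y)}u\Big)^{p-1}\le C\,R^{p-n}.
\]
\end{theorem}

To our knowledge Theorem \ref{main} is new for the Euclidean norm in cones when $p\le\frac{N+1}3$. For degenerate norms it seems to be new even in $\mathcal D^{1,p}(\R^N)$. Examples are the crystalline norms and the orthotropic equation $-\sum_i\partial_i(|\partial_iu|^{p-2}\partial_iu)=u^{p^*-1}$. Taking $w\equiv1$ and $n>N$, it also excludes positive solutions for every subcritical power $u^q$ with $q>p-1$, for all norms and convex domains (compare \cite{SZ,CDGL}). We do not treat curved metrics, nor the monotone factors $h(u)$ allowed in \cite{Zh}.

The proofs in \cite{CFR,Zh,Le,HSW} rest on a Bochner identity and on the ellipticity of the linearized operator, which is lost for a general norm. We work instead with the distance between two level sets. The argument runs as follows.
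\begin{itemize}
\item[i)] Section \ref{s2} collects comparison and approximation results.
\item[ii)] In Section \ref{s3} we show that this distance, as a function of the two levels, is a supersolution of an elliptic equation in the plane \emph{which does not involve $H$, $\Omega$ or $w$}. This gives a Hopf lemma and gradient bounds.
\item[iii)] In Section \ref{s4} we deduce Theorem \ref{harnack} and the decay of $u$ at infinity.
\item[iv)] In Section \ref{s5} we prove radial symmetry and conclude.
\end{itemize}
The use of two-point functions for gradient bounds comes from Ishii and Lions \cite{IL} and Andrews and Xiong \cite{AX}. The plan of proving a Schoen-type inequality by selecting a point and following the solution through the scales is that of \cite{Zh}, also used in \cite{Le,HSW}. For smooth data, Lemma \ref{gradient}(ii) corresponds to the sharp $P$-function bound of those papers.

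\section{Preliminary results}\label{s2}

We write $p'=\frac p{p-1}$, $\alpha=\frac{n-p}{p-1}$, $\|\xi\|_*=H(-\xi)$ and $a=\partial(\|\cdot\|_*^p/p)$. The map $a$ is monotone, and $X\in a(\xi)$ means that $X\cdot\xi=\|\xi\|_*^p$ and $\|X\|=\|\xi\|_*^{p-1}$. Unless otherwise stated, $c,C>0$ depend only on $N,n,p,H$; in particular $\|-z\|\le C\|z\|$. Topological notions are relative to $\overline\Omega$, integrals are taken with respect to $\mu$, and $B_r=B_r(0)$ with $0\in\overline\Omega$.

We write $\dv_\mu V\le g$ if $-\int V\cdot\nabla\varphi\le\int g\varphi$ for all Lipschitz $\varphi\ge0$ with compact support, \emph{not required to vanish on $\partial\Omega$}. Equalities and reverse inequalities are understood likewise.

By concavity,
\begin{equation}\label{conc}
w(y+s(x-y))\ge s^{n-N}w(x)\qquad(y\in\overline\Omega,\ x\in\Omega,\ 0<s<1).
\end{equation}
Hence $\int\varphi(y+s(x-y))\,d\mu(x)\le s^{-n}\int\varphi$ for $\varphi\ge0$, and therefore
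\begin{equation}\label{BG}
r^{-n}\mu(B_r(y))\ \text{ is nonincreasing},\qquad \dv_\mu(x-y)\le n .
\end{equation}
If $y$ is a vertex, then $\dv_\mu(x-y)=n$, which shows that the functions \eqref{bubble} are solutions.

From \eqref{conc} one also gets the density of smooth functions in $W^{1,p}(\mu)$ (dilate and mollify) and the Poincar\'e inequality on balls (integrate along segments). Together with \eqref{BG} this yields the scale invariant Sobolev inequality with exponent $p^*$ \cite{HK}. Moser's iteration uses only these facts and the growth of $a$. So the following classical estimates \cite{Se,T1,BB} hold up to $\partial\Omega$, with constants independent of $\Omega$ and $w$. Let $V\in a(-\nabla u)$ and $\dv_\mu V=g$.
\begin{itemize}
\item[(E1)] If $|g|\le M(1+|u|^{p-1})$, then $u$ satisfies local $L^\infty$ and H\"older bounds in terms of $M$ and of the $L^p$ mean of $u$.
\item[(E2)] If $u,g\ge0$ in $B_{Cr}$ and $0<s<n/\alpha$, then $\int_{B_r}u^s\le C_s\,\mu(B_r)\inf_{B_r}u^s$.
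\item[(E3)] If $u,g\ge0$ in $B_{Cr}$, then $\int_{B_r}g\le Cr^{-p}\mu(B_r)\inf_{B_r}u^{p-1}$.
\end{itemize}
Estimate (E3) follows from (E2) by testing with $\zeta^p$ and $\zeta^pu^{-\sigma}$, where $\zeta$ is a cutoff and $\sigma$ is small; the computation is written out in \cite[Section 2]{Le}. Since $u^{p^*-p}\in L^{n/p}_{loc}$, solutions to $\mathcal P^*$ are locally bounded, as in \cite{T2}. Thus they are continuous and positive in $\overline\Omega$.

We shall mostly work with $b=u^{-1/\alpha}$, which solves
\begin{equation}\label{eqb}
\dv_\mu(b^{1-n}X)=n\kappa\,b^{-n-p'},\qquad X\in a(\nabla b),
\end{equation}
with $\kappa=\alpha^{1-p}/n$. We allow any $\kappa>0$. In terms of $u=b^{-\alpha}$, equation \eqref{eqb} reads
\[
\dv_\mu V=f(u):=n\kappa\alpha^{p-1}u^{p^*-1},\qquad V\in a(-\nabla u).
\]
The function $t^{-1}b(y+sx)$ solves \eqref{eqb} with constant $\kappa s^pt^{-p-p'}$, for another admissible domain and weight. We call the case $s=t$ \emph{rescaling by $s$}; it replaces $\kappa$ with $\kappa s^{-p'}$.

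\begin{lemma}\label{radial}
Let $b$ solve \eqref{eqb} in a neighborhood of $\overline{B_R(y)}$.
\begin{itemize}
\item[(i)] For $r\le R$, $m(r)=\min_{\overline{B_r(y)}}u$ is a concave function of $r^{-\alpha}$.
\item[(ii)] If $b(y)=t_2$ and $b\le t_1$ in $B_R(y)$, then
\[
R\le\Theta_\kappa(t_1,t_2):=\Big[\frac{p'}\alpha\,\big(t_1^{\,n+p'}/\kappa\big)^{\frac1{p-1}}\,(t_2^{-\alpha}-t_1^{-\alpha})\Big]^{1/p'}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $r=\|x-y\|$. If $\phi=\phi(r)$ is nonincreasing, then $W=|\phi'|^{p-1}(x-y)/r$ lies in $a(-\nabla\phi)$. Suppose that $\dv_\mu W\le g<f(u)$ in a ball or annulus centered at $y$, and that $\phi\le u$ on its bounding spheres. Testing with $(\phi-u)^+$ and using the monotonicity of $a$, we get $\phi\le u$ inside.

For (i), take the function $\phi=c_1+c_2r^{-\alpha}$ that agrees with $m$ at two radii. Then $c_2\ge0$, and $g=0$ is allowed by \eqref{BG}. For (ii), take $\phi=t_1^{-\alpha}+c_1(R^{p'}-r^{p'})$ with $g=n(p'c_1)^{p-1}<f(t_1^{-\alpha})$, evaluate at $y$, and let $g\uparrow f(t_1^{-\alpha})$.
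\end{proof}

We do not know beforehand that $b$ is Lipschitz. So, for $0<\eps\le1/4$ and a convex set $E$, we use the \emph{coarse slope}
\[
S(E)=\sup\Big\{\frac{b(x)-b(y)}{\|x-y\|}\ :\ x,y\in E,\ b(x)=(1+\eps)b(y)\Big\},\qquad\sup\emptyset=0 .
\]
It is finite when $E$ is compact. If $S(E)\le S$, cutting a segment where it first meets the levels $(1+\eps)^ib(y)$ gives
\begin{equation}\label{L}
b(x)\le(1+\eps)\big(b(y)+S\|x-y\|\big)\qquad(x,y\in E).
\end{equation}
Thus $b$ is comparable to $b(y)$ in $E\cap B_{cb(y)/S}(y)$. Moreover, Lemma \ref{radial}(ii) with $t_1=3b(y)$ gives
\begin{equation}\label{kap}
\kappa\,b(y)^{-p'}\le CS^p\qquad\text{whenever }B_{b(y)/S}(y)\subset E .
\end{equation}

The next lemma says that a single long pair of points for which \eqref{L} is almost sharp traps a sublevel set.

\begin{lemma}\label{trap}
There are $\Lambda>2$ and $\eta_0\in(0,1/4)$ with the following property. Let $b$ solve \eqref{eqb} in $E=B_{C\Lambda}(y)$, with $S(E)\le1$ and $\eps\le\eta_0$. Assume that $b(y)\le2\eta_0$ and that $b(x)\ge2-\eta_0$ for some $x\in B_2(y)$. Then $\sup_{B_\Lambda(y)}b\ge\Lambda/2$, and the component of $\{b<8\}$ containing $y$ lies in $B_\Lambda(y)$.
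\end{lemma}

\begin{proof}
We have $m(1)\ge1-C\eta_0$ by \eqref{L}, and $m(2)\le2^{-\alpha}+C\eta_0$. By Lemma \ref{radial}(i), $m(\Lambda)\le\Lambda^{-\alpha}+C\eta_0$. This is at most $(\Lambda/2)^{-\alpha}$ if $\eta_0$ is small in terms of $\Lambda$, which is the first claim. By (E2),
\[
\int_{B_\Lambda(y)}b^{\frac12-n}\le C\Lambda^{\frac12-n}\mu(B_\Lambda(y)).
\]
Suppose that the component leaves $B_\Lambda(y)$. Then it contains the centers of $c\Lambda$ disjoint unit balls in $B_\Lambda(y)$. On each of them $b\le12$ by \eqref{L}, and each has measure at least $c\Lambda^{-n}\mu(B_\Lambda(y))$ by \eqref{BG}. Hence $\Lambda^{1-n}\le C\Lambda^{\frac12-n}$, which is false for large $\Lambda$.
\end{proof}

\begin{lemma}\label{approx}
Let $b$ solve \eqref{eqb} in $B_{R'}$ and let $R<R'$. There exist increasing smooth convex domains $\Omega_k\Subset\Omega$ whose union contains $\Omega\cap B_R$, smooth admissible weights $w_k$ on $\overline\Omega_k$, norms $H_k\to H$ that are smooth with $D^2H_k^2>0$ off the origin, and functions $b_k\in C^1(\overline\Omega_k\cap B_R)$ such that
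\[
\dv_{\mu_k}\big(b_k^{1-n}a_k(\nabla b_k)\big)=F_k,\qquad \sup_{\overline\Omega_k\cap B_R}\big(|b_k-b|+|F_k-n\kappa b^{-n-p'}|\big)\to0 .
\]
Moreover $F_k$ is continuous, and $b_k$ is $C^2$ near every point of $\Omega_k\cap B_R$ where $\nabla b_k\ne0$.
\end{lemma}

\begin{proof}
Take $R<R_1<R_2<R'$, $O=\Omega\cap B_{R_2}$, and a cutoff $\chi$ supported in $B_{R_2}$ with $\chi=1$ in $B_{R_1}$. Testing the equation with $\chi\varphi$ shows that $u$ is the unique minimizer in $W^{1,p}(O,\mu)$ of the strictly convex functional
\[
J(z)=\int_O\Big[\tfrac1pH(\nabla z)^p+\tfrac1p|z-u|^p+(1-\chi)V\cdot\nabla z-(\chi f(u)+V\cdot\nabla\chi)\,z\Big].
\]
Exhaust $O$ by smooth convex domains $\Omega_k\Subset O$. Mollify $w^{1/(n-N)}$ so that $\sup_{\Omega_k}|w_k/w-1|\to0$, and choose $H_k\to H$ as in the statement. Let $u_k$ minimize the functional $J_k$ obtained by replacing $O,w,H$ with $\Omega_k,w_k,H_k$.

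Since $J_k(u_k)\le J_k(u)\to J(u)$, the norms of $u_k$ in $W^{1,p}(\Omega_k,\mu)$ are bounded. The integrands are convex and bounded below by a fixed integrable function, so every local weak limit $z$ has $J(z)\le J(u)$. Hence $u_k\to u$ in $L^p_{loc}(O)$. In $B_{R_1}$ we have
\[
\dv_{\mu_k}a_k(-\nabla u_k)=f(u)-|u_k-u|^{p-2}(u_k-u).
\]
By (E1) the $u_k$ are uniformly H\"older continuous in $\overline\Omega_k\cap B_R$, so $u_k-u\to0$ uniformly there. The regularity follows from the $C^{1,\beta}$ estimates for conormal problems \cite{Lieb} and from Schauder theory. Take $b_k=u_k^{-1/\alpha}$.
\end{proof}

\section{The distance between level sets}\label{s3}

Put $\gamma=\frac{p-1}{n-1}\in(0,1)$. Let $\omega(t_1,t_2)$ be a $C^2$ function with partial derivatives $\omega_1>0>\omega_2$. For $\kappa\ge0$ define $q_i=1/|\omega_i|$ and
\begin{equation}\label{k}
k_1=\frac{q_1}{t_1}+\frac{n\kappa\,q_1^{1-p}}{(n-1)t_1^{1+p'}}+\gamma q_1^2\omega_{11},\qquad
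k_2=\frac{q_2}{t_2}+\frac{n\kappa\,q_2^{1-p}}{(n-1)t_2^{1+p'}}-\gamma q_2^2\omega_{22}.
\end{equation}
A \emph{$\kappa$-profile on $(0,T)$} is a function $d:\{0<t_2\le t_1<T\}\to[0,\infty]$ with the following properties.
\begin{itemize}
\item[(P1)] $d$ is lower semicontinuous, vanishes exactly on the diagonal, and $d(t_1,t_3)\ge d(t_1,t_2)+d(t_2,t_3)$ for $t_1\ge t_2\ge t_3$.
\item[(P2)] If $\kappa>0$, there is $t_0\in(0,T)$ such that $d(t_1,t_2)=\infty$ for $t_2<\min\{t_0,t_1\}$, and $d(t,t_0)\le\Theta_\kappa(t,t_0)$ for $t_0<t<T$.
\item[(P3)] If $d-\omega$ has a finite local minimum at a point off the diagonal where $k_1,k_2>0$, then $d\le 1/k_1-1/k_2$ at that point.
\end{itemize}
Geometrically, (P3) says that the radii of mean curvature of two level sets, at their closest points, differ by at least their distance. If $d$ is a $\kappa$-profile, the rescaled function $d(st_1,st_2)/s$ is a $\kappa s^{-p'}$-profile.

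We call $(b(x),b(y))$ the \emph{levels} of the pair $(x,y)$. Profiles arise in two ways.
\begin{itemize}
\item[(A)] Let $b_j$ solve \eqref{eqb} in $B_{L_j}$, with varying domains and weights, $\kappa_j\to\kappa\ge0$, $L_j\to\infty$, $b_j(0)=1$ and $S(B_{L_j})\le1$. Let $T=\infty$. For $t_1>t_2$, let $d(t_1,t_2)$ be the infimum of $\liminf\|x_j-y_j\|$ over all subsequences and all pairs with $\|y_j\|=o(L_j)$ whose levels tend to $(t_1,t_2)$.
\item[(B)] Let $b$ solve \eqref{eqb} in a ball, and let $D\neq\emptyset$ be a union of components of $\{b<T\}$ that is relatively compact in this ball. For $t_1>t_2$, let $d(t_1,t_2)$ be the infimum of $\|x-y\|$ over the pairs in $D$ with levels $(t_1,t_2)$.
\end{itemize}
In both cases $\inf\emptyset=\infty$, and $d=0$ on the diagonal.

\begin{proposition}\label{profile}
In both cases $d$ is a $\kappa$-profile on $(0,T)$.
\end{proposition}

\begin{proof}
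We regard (B) as a constant sequence in which only points of $D$ are considered. A diagonal argument in case (A), and compactness in case (B), show that $d$ is lower semicontinuous and that finite infima are attained. Superadditivity follows by cutting the segment of an optimal pair at the intermediate level; in case (B) such a segment lies in $D$.

In case (A), by \eqref{L} and (E1), the $b_j$ have a common modulus of continuity at the points $y_j$ with $\|y_j\|=o(L_j)$ and level in a compact subset of $(0,\infty)$. In case (B), $b$ is uniformly continuous in $D$. Hence $d>0$ off the diagonal.

For (P2), let $t_0$ be the infimum of the limits of $b_j(y_j)$. It is positive, by \eqref{kap} in case (A). The bound on $d(t,t_0)$ follows from Lemma \ref{radial}(ii) and lower semicontinuity.

Suppose that (P3) fails at $\bar t$, and let $\bar d=d(\bar t)$. Subtracting $|t-\bar t|^4$ from $\omega$ and adding a constant, we may assume that the minimum is strict and equal to $0$. Put $\lambda_2=1/k_2(\bar t)$ and $\lambda_1=\lambda_2+\bar d$. Then $\lambda_1k_1(\bar t)>1$, that is,
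\begin{equation}\label{viol}
\lambda_1^2k_1-\lambda_2^2k_2>(\lambda_1-\lambda_2)^2/\bar d\qquad\text{at }\bar t .
\end{equation}

\noindent\emph{Step 1. A sup-convolution.}
Let $Q=I_1\times I_2$ be a small closed square centered at $\bar t$, and let $Q'$ be the concentric square of half the size. Fix $\sigma>0$, small in terms of $Q$, so that $d\ge\omega$ in $Q$ and $d\ge\omega+3\sigma$ in $\overline{Q\setminus Q'}$. Finally fix a large $L$. In the rest of the proof, constants may depend on $\omega,\kappa,Q,\sigma$ and on the modulus of continuity above. They do not depend on $L$, on $j$, or on the approximation chosen next.

Take an optimal sequence of pairs for $\bar t$ and a large $j$. Replace $b_j$ by a close approximation from Lemma \ref{approx}, translate, and drop all indices. By the definition of $d$, we obtain smooth data and a function $b$ with these properties.
\begin{itemize}
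\item[(a)] If a pair with $y\in B_{2L}$ has levels $t\in Q$ and $\|x-y\|\le\omega(t)+2\sigma$, then $t\in Q'$ and $\|x-y\|\ge\omega(t)-\sigma$.
\item[(b)] Some pair $(\bar x,0)$ has levels $t\in Q'$ and $\|\bar x\|\le\omega(t)+\sigma$.
\item[(c)] $\dv_\mu(b^{1-n}a(\nabla b))=F$, with $|F-n\kappa b^{-n-p'}|\le\sigma$ where $b\in I_1\cup I_2$.
\end{itemize}
Put $\hat\omega=\omega+2\sigma$. Let $G$ be the set of $y\in B_{2L}$ such that $b(y)\in I_2$ and $\|x-y\|<\hat\omega(b(x),b(y))$ for some $x$ with $b(x)\in I_1$. For $y\in G$ define
\[
\tilde b(y)=\max\big\{t\in I_2:\ \|x-y\|\le\hat\omega(b(x),t)\text{ for some $x$ with }b(x)\in I_1\big\}.
\]
By (a), $G$ is open and $0<\tilde b-b\le C\sigma$, with $C$ independent of $\sigma$. So at an optimal $x$ the point $(b(x),\tilde b(y))$ is interior to $Q$, and $\|x-y\|=\hat\omega(b(x),\tilde b(y))$.

Define $\Psi$ by $\hat\omega(t_1,\Psi(t_1,r))=r$. Locally, $\tilde b$ is the maximum of the functions $\Psi(b(x),\|x-\cdot\|)$ over a compact set of points $x$ at positive distance. Hence $\tilde b$ is locally semiconvex, and $c\le|\nabla\tilde b|\le C$ a.e. By compactness, $\tilde b-b\to0$ at $\partial G\cap B_{2L}$.

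\noindent\emph{Step 2. The function $\tilde b$ is a strict subsolution.}
Let $y\in G\cap\Omega$ be a point where $\tilde b$ is twice differentiable, and let $x$ be optimal for $y$. Put
\[
\ell=\|x-y\|,\qquad e=(x-y)/\ell,\qquad \xi=\nabla\|\cdot\|(e),\qquad(t_1,t_2)=(b(x),\tilde b(y)).
\]
The function $\|x'-y'\|-\omega(b(x'),\tilde b(y'))$ has a local minimum at $(x,y)$. If $x\in\partial\Omega$, then $\omega_1\nabla b(x)=\xi+\theta\nu$ with $\theta\ge0$, where $\nu$ is the outer normal. Monotonicity and the convexity of $\Omega$ then give $a(\xi+\theta\nu)\cdot\nu\ge a(\xi)\cdot\nu=e\cdot\nu>0$, contradicting the Neumann condition. Thus $x\in\Omega$, $\nabla b(x)=q_1\xi$ and $\nabla\tilde b(y)=q_2\xi$.

Let $D_1=D^2b(x)/q_1$ and $D_2=D^2\tilde b(y)/q_2$. The second variations in the directions $(e,0)$, $(0,e)$ and $(\lambda_1\tau,\lambda_2\tau)$, with $\tau\cdot\xi=0$, give
\[
D_1e\cdot e\le-q_1^2\omega_{11},\qquad D_2e\cdot e\ge q_2^2\omega_{22},
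\]
\[
(\lambda_1^2D_1-\lambda_2^2D_2)\tau\cdot\tau\le(\lambda_1-\lambda_2)^2\,D^2\|\cdot\|(x-y)\,\tau\cdot\tau .
\]
The matrix $\mathsf B=D^2\|\cdot\|_*(\xi)$ is nonnegative and $\mathsf B\xi=0$. Differentiating the identity $\nabla\|\cdot\|_*(\nabla\|z\|)=z/\|z\|$ gives $\tr(\mathsf B\,D^2\|\cdot\|(x-y))=(N-1)/\ell$.

If $n>N$, the function $g(s)=\partial_e\log w(y+se)/(n-N)$ satisfies $g'\le-g^2$ by concavity. Let $\lambda(s)$ be affine with $\lambda(0)=\lambda_2$ and $\lambda(\ell)=\lambda_1$. Then $(\lambda^2g)'\le(\lambda')^2$, which we integrate over $(0,\ell)$. Altogether, the quantities $h_1=\tr(\mathsf BD_1)+\partial_e\log w(x)$ and $h_2=\tr(\mathsf BD_2)+\partial_e\log w(y)$ satisfy
\[
\lambda_1^2h_1-\lambda_2^2h_2\le(n-1)(\lambda_1-\lambda_2)^2/\ell .
\]
Let $F_1=F(x)$, and let $F_2$ be the pointwise value of $\dv_\mu(\tilde b^{1-n}a(\nabla\tilde b))$ at $y$. Since $Da(\xi)=(p-1)e\otimes e+\mathsf B$,
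\[
t_i^{n-1}q_i^{1-p}F_i=h_i+(p-1)D_ie\cdot e-(n-1)q_i/t_i .
\]
Let $\hat k_i$ be the expression \eqref{k} with $n\kappa t_i^{-n-p'}$ replaced by $F_i$. Then $h_1\ge(n-1)\hat k_1$ and $h_2\le(n-1)\hat k_2$, so that
\[
\lambda_1^2\hat k_1-\lambda_2^2\hat k_2\le(\lambda_1-\lambda_2)^2/\ell .
\]
Compare this with \eqref{viol} and use (c). If $Q$ and $\sigma$ were chosen small enough, we get $F_2\ge F(y)+\delta$ for a fixed $\delta>0$.

We claim that $V=b^{1-n}a(\nabla b)$ and $\tilde V=\tilde b^{1-n}a(\nabla\tilde b)$ satisfy
\begin{equation}\label{weak}
\dv_\mu(\tilde V-V)\ge\delta\qquad\text{in }G .
\end{equation}
For test functions supported in $\Omega$ this is standard (compare \cite{JJ}). One modifies $a$ near $0$ into the gradient of a smooth convex function, mollifies the semiconvex function $\tilde b$, and applies Fatou's lemma.

To reach $\partial\Omega$, multiply the test function by $\min\{(\varrho/s-1)^+,1\}$, where $\varrho$ is the Euclidean distance from $\partial\Omega$. The vector $\tilde V(y)$ is a bounded positive multiple of $x-y$, and $(x-y)\cdot\nabla\varrho(y)\ge-\varrho(y)$ because $\varrho$ is concave. So the additional term is at least $-C\mu(\{\varrho<2s\})$, which tends to $0$ with $s$. This proves \eqref{weak}.

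\noindent\emph{Step 3. Conclusion.}
Let $z=b^{-\alpha}-\tilde b^{-\alpha}$ in $G$ and $z=0$ elsewhere. This function is locally Lipschitz in $B_{2L}$, and $0\le z\le C$. By monotonicity, $\mathcal E=(\tilde V-V)\cdot\nabla z\ge0$ in $G$. Since $\nabla\tilde b$ is bounded, $|\tilde V-V|\le C(1+\mathcal E^{1/p'})$. Test \eqref{weak} with $z\zeta^{n+1}$, where $\zeta=(1-\|y\|/L)^+$:
\[
\int_G(\mathcal E+\delta z)\zeta^{n+1}\le\frac CL\int_Gz\,\zeta^n(1+\mathcal E^{1/p'}).
\]
By Young's inequality,
\[
\int z\zeta^{n+1}\le C\int z\zeta^{n+1}\big((L\zeta)^{-1}+(L\zeta)^{-p}\big).
\]
The part of the right side where $L\zeta$ exceeds a large constant is absorbed by the left side. Elsewhere the integrand is at most $CL^{-n-1}$. By \eqref{BG}, $\int z\zeta^{n+1}\le C\mu(B_1)/L$.

On the other hand, (b) and the modulus of continuity give $z\ge c$ in $B_c$. Hence $\int z\zeta^{n+1}\ge c\mu(B_1)$. This is a contradiction for large $L$.
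\end{proof}

The rest of this section takes place in the plane of the levels. We start with a Hopf lemma.

\begin{lemma}\label{hopf}
For every $\eta\in(0,1/4)$ there is $\delta=\delta(\eta)\in(0,1)$ with the following property. Let $d$ be a $\kappa$-profile on $(0,4)$ with $\kappa\le\delta$, $d\ge t_1-t_2-\delta$ and $d(2,\eta)\ge2$. Then
\[
d(t_1,t_2)\ge(1+\delta)(t_1-t_2)\qquad\text{for }1-\delta\le t_2\le t_1\le1+\delta .
\]
\end{lemma}

\begin{proof}
By (P1), $d\ge2\ge t_1-t_2+\eta/4$ in the rectangle $\Gamma=[2,2+\eta/4]\times[\eta/2,\eta]$. Choose a closed ellipse in $\{0<t_2\le t_1<4\}$ that is tangent to the diagonal at $(1,1)$ and has the center of $\Gamma$ in its interior. Let $g$ be its Minkowski functional about that center. Fix $s>0$ such that $\{g\le s\}$ is interior to $\Gamma$ and $\{g\le1+s\}\subset(0,4)^2$. These inclusions persist when $g$ is translated by $(\tau,\tau)$ with $|\tau|$ small, and what follows is uniform in such $\tau$.

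In $G=\{s\le g\le1+s,\ t_2\le t_1\}$ the function $g$ is smooth and $\nabla g\neq0$. So for large $A$ the function $\phi=e^{-Ag}-e^{-A}$ satisfies
\[
\mathcal L\phi:=\gamma(t_1^2\phi_{11}+t_2^2\phi_{22})-t_1\phi_1-t_2\phi_2>0\qquad\text{in }G .
\]
For $\omega=t_1-t_2+\sigma\phi$, formula \eqref{k} gives $k_i=1/t_i+O(\sigma+\kappa)$ and
\[
1/k_1-1/k_2=t_1-t_2-\sigma\mathcal L\phi+O(\sigma^2+\kappa).
\]
Fix $\sigma\le\eta/4$ small, and then $\delta$ much smaller. The right side is then less than $t_1-t_2-\delta\le d$. By (P3), $d-\omega$ has no finite local minimum in the interior of $G$.

On $\partial G$ we have $d\ge\omega$. Indeed $\{g=s\}\subset\Gamma$, $\phi\le0$ on the diagonal, and $\sigma\phi\le-\delta$ on $\{g=1+s\}$. Therefore $d\ge\omega$ in $G$. At the points $(1+\tau+\ell,1+\tau-\ell)$ with small $\ell\ge0$, the function $\phi$ is at least a fixed positive multiple of $\ell$. The claim follows after reducing $\delta$.
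\end{proof}

\begin{lemma}\label{gradient}
Let $d$ be a $\kappa$-profile on $(0,T)$ with $\kappa>0$, and let $t_0<T'<T$. Assume that $d\ge(t_1-t_2)/\bar q$ whenever $t_2\le t_1\le T'$ are both close to $T'$.
\begin{itemize}
\item[(i)] For all $t_2\le t_1\le T'$ we have $d\ge(t_1-t_2)\,(\bar q^{\,p}+\kappa T'^{-p'})^{-1/p}$.
\item[(ii)] If $T=\infty$ and the assumption holds for all large $T'$ with the same $\bar q$, then
\[
d(t_1,t_2)\ge\int_{t_2}^{t_1}(\kappa t_0^{-p'}-\kappa t^{-p'})^{-1/p}\,dt\qquad(t_0\le t_2\le t_1).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By (P2) it is enough to work in $\Delta=\{t_0\le t_2\le t_1\le T'\}$.

\noindent\emph{Step 1. A comparison principle.}
Let $q$ be smooth and positive near $[t_0,T']$, and let $\omega_q=\int_{t_2}^{t_1}dt/q$. For this function $k_i=k(t_i)$, where
\[
k=\frac qt+\frac{n\kappa\,q^{1-p}}{(n-1)t^{1+p'}}-\gamma q' .
\]
Assume that $q(T')>\bar q$, that $k>0$, and that $d>1/k(t_1)-1/k(t_2)$ in $\Delta$ off the diagonal. We claim that $d\ge\omega_q$ in $\Delta$.

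Otherwise $d-\omega_q$ has a negative minimum in $\Delta$. It is not attained where $t_1=T'$, because by superadditivity and $q(T')>\bar q$, lowering $t_1$ slightly would decrease $d-\omega_q$. Since $d=\infty$ for $t_2<t_0$, it is a local minimum in the plane. This contradicts (P3).

Take $q=At^{1+\tau}$ with $\tau>0$, $\gamma(1+\tau)<1$ and $A$ large. Then $k$ is positive and increasing on $[t_0,T']$, so the claim applies. Thus $d\ge c_0(t_1-t_2)$ in $\Delta$ for some $c_0>0$.

\noindent\emph{Step 2. A family of barriers.}
Let $\beta=\gamma/p$, and note that $n\beta<1$ because $p<n$. Given a smooth $\varphi(t)$, put
\[
\Pi=K+\varphi,\qquad q_K=(\Pi-\kappa t^{-p'})^{1/p},\qquad M=\Pi-\beta t\varphi' .
\]
Using $1/p'=(n-1)\beta$, for $q=q_K$ one computes
\[
k=\frac M{t\,q^{p-1}},\qquad q\Big(\frac1k\Big)'=1-\frac t{M^2}\big(q^pM'-n\beta M\varphi'\big).
\]
Suppose that for every $K>K_0$ we have, on $[t_0,T']$,
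\begin{equation}\label{bar}
q_K>0,\qquad q_K(T')>\bar q,\qquad M>0,\qquad q_K^pM'>n\beta M\varphi' .
\end{equation}
Then $d\ge\omega_{q_K}$ in $\Delta$ for every $K>K_0$. Indeed, this holds for large $K$ by Step 1, and it is a closed condition in $K$. If it holds for some $K^*>K_0$, then for $K$ slightly smaller \eqref{bar} gives $(1/k)'<1/q_{K^*}$. Hence $d>1/k(t_1)-1/k(t_2)$, and Step 1 shows that it holds for $K$.

\noindent\emph{Step 3. Proof of (i).}
Take $\varphi=-\sigma t^{1/\beta}$, with $\sigma>0$ so small that $\kappa t^{-p'}-\varphi$ has negative derivative on $[t_0,T']$. Then $M=K$, and \eqref{bar} holds with $K_0=\max\{K_1,K_2\}$, where
\[
K_1=\bar q^{\,p}+\kappa T'^{-p'}-\varphi(T'),\qquad K_2=\kappa t_0^{-p'}-\varphi(t_0).
\]
Suppose that $K_2\ge K_1$. Then $d\ge\omega_{q_{K_2}}$ by monotone convergence. As $t\downarrow t_0$ we have $q_{K_2}^p\sim p'A(t-t_0)$, where $A=\kappa t_0^{-1-p'}+\varphi'(t_0)/p'$. Consequently
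\[
\omega_{q_{K_2}}(t,t_0)^{p'}\sim p'A^{-\frac1{p-1}}(t-t_0),\qquad\Theta_\kappa(t,t_0)^{p'}\sim p'\big(\kappa t_0^{-1-p'}\big)^{-\frac1{p-1}}(t-t_0).
\]
Since $\varphi'(t_0)<0$, this contradicts (P2). So $K_0=K_1$. As $q_K\le K^{1/p}$, we obtain (i) by letting $K\downarrow K_1$ and $\sigma\to0$.

\noindent\emph{Step 4. Proof of (ii).}
Fix $K_0>\kappa t_0^{-p'}$ and $\vartheta\in(n\beta,1)$, and put $E(t)=K_0/(K_0-\kappa t^{-p'})$. Let $\phi$ solve
\[
\beta t\phi''=(1-\beta-\vartheta E)\phi',\qquad\phi(t_0)=0,\quad\phi'(t_0)=1 .
\]
Then $\phi'>0$. Also $\phi\to\infty$, because $t\phi''/\phi'\to(1-\vartheta)/\beta-1>-1$ as $t\to\infty$.

Take $\varphi=\sigma\phi$ and $K>K_0$. Then $M'=\vartheta E\varphi'>0$, so $0<M\le\Pi$ for small $\sigma$. Since $\Pi\ge K_0$, we have $q_K^p\ge\Pi/E$. Thus $q_K^pM'\ge\vartheta\Pi\varphi'>n\beta M\varphi'$, and \eqref{bar} holds for all large $T'$. Now let $T'\to\infty$, then $\sigma\to0$, and finally $K\downarrow K_0\downarrow\kappa t_0^{-p'}$.
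\end{proof}

Combining the two lemmas, an almost extremal pair at low levels forces a long almost extremal pair at the top.

\begin{lemma}\label{key}
For every $\eta\in(0,1/4)$ there is $\eps_1=\eps_1(\eta)<\min\{\eta,\delta(\eta)/4\}$, $\eps_1>0$, with the following property. Let $d$ be a $\kappa$-profile on $(0,4)$ with $\kappa\le\eps_1$ and $d\ge t_1/(1+\eps_1)-t_2$. Assume that
\[
d(s_1,s_2)\le(1+\eps_1)(s_1-s_2)\qquad\text{for some }s_2<s_1\le1+\eps_1,
\]
and that either $\kappa>0$ or $s_2\ge1$. Then $d(2,\eta)<2$.
\end{lemma}

\begin{proof}
Choose $\eps_1$ so that also $(1+\delta)^{-p}+\eps_1<(1+\eps_1)^{-p}$, where $\delta=\delta(\eta)$. If $d(2,\eta)\ge2$, Lemma \ref{hopf} applies. For $s_2\ge1$ this is already a contradiction. For $\kappa>0$ we reach one through Lemma \ref{gradient}(i), with $T'=1+\delta$ and $\bar q=1/(1+\delta)$.
\end{proof}

\section{Decay estimates}\label{s4}

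Let $\Lambda$ and $\eta_0$ be given by Lemma \ref{trap}. From now on $\eta_1=\eps_1(\eta_0)$, and the coarse slope is computed with $\eps=\eps_1(\eta_1)$. Thus $\eps<\eta_1<\eta_0$.

\begin{proposition}\label{slope}
If $b$ solves \eqref{eqb} in $B_{4R}$, then $S(B_{2R})\le CR^{-1}\sup_{B_{4R}}b$.
\end{proposition}

\begin{proof}
Otherwise, for each $j$ there is a solution with $T=\sup_{B_{4R}}b<\infty$ and $S(B_{2R})\ge j(j+1)T/R$.

\noindent\emph{Step 1. Selection of a point.}
Write $S(r)=S(B_r)$, and set $r_0=2R$, $r_{i+1}=r_i+jT/S(r_i)$. As long as $S(r_{i+1})>(1+1/j)S(r_i)$, the increments are dominated by a geometric series with sum at most $R$. Since $S(3R)<\infty$, there is $i$ with $r_{i+1}\le3R$ and $S(r_{i+1})\le(1+1/j)S(r_i)$.

Choose a pair $(x,y)$ in $B_{r_i}$ that realizes $S(r_i)$ up to a factor $1+1/j$. Put $b_j(z)=b(y+sz)/b(y)$, with $s=b(y)/S(r_{i+1})$, and $L_j=jT/b(y)\ge j$. Then $b_j$ is a solution in $B_{L_j}$, and
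\[
b_j(0)=1,\qquad S(B_{L_j})\le1,\qquad b_j\le L_j/j .
\]
Moreover $b_j=1+\eps$ at a point of norm at most $\eps(1+1/j)^2$. By \eqref{kap}, $\kappa_j\to\kappa\ge0$ along a subsequence. The profile given by (A) satisfies $d\ge t_1/(1+\eps)-t_2$ and $d(1+\eps,1)\le\eps$.

\noindent\emph{Step 2. A long pair.}
Fix $s\ge1$ with $\kappa s^{-p'}<\eps$, taking $s=1$ if $\kappa=0$. Lemma \ref{key} with $\eta=\eta_1$, applied to the profile rescaled by $s$, gives $d(2s,\eta_1s)<2s$.

Take a corresponding sequence of pairs, move its lower point to the origin, and rescale by $s$. For arbitrarily large $j$ we obtain a solution $b$ in $B_L$, with $L=L_j/(2s)$, whose constant $\kappa$ is at most $\eps$ and which satisfies
\begin{equation}\label{small}
S(B_L)\le1,\qquad\sup_{B_L}b\le2L/j .
\end{equation}
In addition there is $x_*\in B_2$ such that the levels of $(x_*,0)$ are as close as we wish to $(2,\eta_1)$. Since $(1+\eta_1)(2-\eta_1)>2$, we may assume that
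\begin{equation}\label{pair}
b(0)\le2\eta_0,\qquad2-\eta_0\le b(x_*)\le2+\eta_1,\qquad\|x_*\|\le(1+\eta_1)\big(b(x_*)-b(0)\big).
\end{equation}

\noindent\emph{Step 3. Induction on the scales.}
Let $D(t)$ be the component of $\{b<t\}$ containing $0$. By \eqref{L}, $x_*\in D(8)$. We claim that for $s=1,2,4,\dots$, as long as $s\le cL$,
\begin{equation}\label{ind}
D(8s)\subset B_{C\Lambda s}\qquad\text{and}\qquad\sup_{B_L}b\ge\Lambda s/2 .
\end{equation}
For $s=1$ this is Lemma \ref{trap}. Let $s\ge2$ and assume \eqref{ind} for $s/2$. Then $D(4s)$ is relatively compact in $B_L$, so it defines a profile by (B), with $\kappa>0$. By \eqref{L} and \eqref{pair}, this profile rescaled by $s$ satisfies the assumptions of Lemma \ref{key} with $\eta=\eta_0$. Hence there are $x,y\in D(4s)$ with
\[
b(x)=2s,\qquad b(y)=\eta_0s,\qquad\|x-y\|<2s .
\]
Lemma \ref{trap}, rescaled by $s$, gives $\sup b\ge\Lambda s/2$ and $D(8s)\subset B_{\Lambda s}(y)$. Since $0\in D(8s)$, we have $\|y\|\le C\Lambda s$, and \eqref{ind} follows. The same pair \eqref{pair} is used at every scale, so no errors accumulate.

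The largest admissible $s$ yields $\sup_{B_L}b\ge cL$. This contradicts \eqref{small} for large $j$.
\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{harnack}}]
Let $y=0$ and $T=\sup_{B_{4R}}b$, which we may assume finite. By Proposition \ref{slope}, $S(B_{2R})\le S:=CT/R$, with $C\ge1$. For $x\in B_R$ we have $B_{b(x)/S}(x)\subset B_{2R}$. So \eqref{kap} gives $b(x)^{-p'}\le C(T/R)^p$. Since $b=u^{-1/\alpha}$, this is the desired inequality.
\end{proof}

\begin{theorem}\label{decay}
Let $u$ be a solution to $\mathcal P^*$. Then $S(\overline\Omega)<\infty$, and the sets $\{b\le t\}$ are compact.
\end{theorem}

\begin{proof}
Here the constants may depend on $u$. Since $m>0$, Lemma \ref{radial}(i) gives $m(r)\ge m(1)r^{-\alpha}$ for $r\ge1$. Thus $b\le C(1+\|x\|)$, and $S(\overline\Omega)<\infty$ by Proposition \ref{slope}.

By Lemma \ref{radial}(ii), $b$ is unbounded, so $S(B_r)\ge c>0$ for large $r$. Proposition \ref{slope} now gives $\sup_{B_r}b\ge cr$ for large $r$. By (E3),
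\[
\int_{B_r}u^{p^*-1}\le Cr^{-n}\mu(B_r).
\]
By \eqref{L} and \eqref{BG}, each ball $B_1(y)\subset B_r$ with $b(y)\le t$ contributes at least $c_tr^{-n}\mu(B_r)$ to this integral. So the number of disjoint such balls is bounded independently of $r$. Hence $\{b\le t\}$ is bounded.
\end{proof}

\section{Radial symmetry of the solutions}\label{s5}

\begin{theorem}\label{sym}
Let $u$ be a solution to $\mathcal P^*$ and let $x_0$ be a maximum point of $u$. Then, with $r=\|x-x_0\|$,
\[
b^{p'}=A_0+A_1r^{p'}\qquad\text{for some }A_0,A_1>0\text{ with }A_0A_1^{p-1}=\kappa .
\]
Moreover $r^{-n}\mu(B_r(x_0))$ does not depend on $r$.
\end{theorem}

\begin{proof}
The point $x_0$ exists by Theorem \ref{decay}. The statement is invariant under dilations, so we may assume that $S(\overline\Omega)\le1/2$. In this proof constants may depend on $u$.

\noindent\emph{Step 1. The sharp gradient bound.}
Apply (B) with $D=\{b<T\}$, for every large $T$. This shows that the distance $d$ between the level sets of $b$ is a $\kappa$-profile on $(0,\infty)$, with $t_0=b(x_0)$. By \eqref{L}, $d\ge2(t_1/(1+\eps)-t_2)$ and $d\ge t_1/(1+\eps)-t_2$.

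For all large $s$, the profile rescaled by $s$ therefore satisfies the assumptions of Lemma \ref{hopf} with $\eta=\eta_0$. Hence Lemma \ref{gradient}(ii) applies with $\bar q=1$. Put
\[
A_0=t_0^{p'},\qquad K=\kappa/A_0,\qquad A_1=K^{\frac1{p-1}},
\]
and define $\rho\ge0$ by $b^{p'}=A_0+A_1\rho^{p'}$. As a function of $\rho$, $b$ has derivative
\[
(K\rho/b)^{\frac1{p-1}}=(K-\kappa b^{-p'})^{1/p}.
\]
So Lemma \ref{gradient}(ii) says that $\rho(x)-\rho(y)\le\|x-y\|$. In particular $u$ is locally Lipschitz, and
\[
\rho\le r,\qquad\theta:=\|\nabla\rho\|_*^p\le1 .
\]

\noindent\emph{Step 2. We have $\rho=r$ near $x_0$.}
The field $Y=bX/K$ belongs to $\rho\,a(\nabla\rho)$, and \eqref{eqb} becomes
\begin{equation}\label{Y}
\dv_\mu Y=n-n(1-\theta)A_1\rho^{p'}b^{-p'} .
\end{equation}
Test \eqref{Y} and the inequality $\dv_\mu(x-x_0)\le n$ with $(r_0-r)^+$, and subtract:
\[
\int_{B_{r_0}(x_0)}(r-Y\cdot\nabla r)\le\frac{nA_1}{A_0}\,r_0^{p'}\int_{B_{r_0}(x_0)}\rho\,(1-\theta).
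\]
On the other hand,
\[
r-Y\cdot\nabla r\ge r-\rho\,\theta^{1/p'}\ge(r-\rho)+\rho(1-\theta)/p' .
\]
For small $r_0$ it follows that $\rho=r$ in $B_{r_0}(x_0)$.

\noindent\emph{Step 3. We have $\rho=r$ everywhere.}
Let $U(r)=(A_0+A_1r^{p'})^{-\alpha/p'}$ and $z=u-U$. Then $z\ge0$, and $z=0$ in $B_{r_0}(x_0)$. The function $U$ solves the radial equation in dimension $n$. So by \eqref{BG} the field $W=|U'|^{p-1}(x-x_0)/r$ satisfies
\begin{equation}\label{WV}
\dv_\mu W\le f(U)\le f(u)=\dv_\mu V .
\end{equation}
Fix $R>r_0+1$. Write $\partial_r=r^{-1}(x-x_0)\cdot\nabla$ and $\mathcal E=(W-V)\cdot\nabla z\ge0$. In $\{r_0\le r\le R\}$ the quantities
\[
\tau=\frac{\|-\nabla u\|_*}{|U'|},\qquad\tau_1=\frac{-\partial_ru}{|U'|},\qquad\tau_2=\frac{V\cdot\nabla r}{|U'|^{p-1}}
\]
are bounded, and $\tau_1\le\tau$, $\tau_2\le\tau^{p-1}$. Since $|\tau^{p-1}-1|$ and $|\tau-1|$ are comparable for bounded $\tau\ge0$,
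\[
\frac{\mathcal E}{|U'|^p}=(\tau-1)(\tau^{p-1}-1)+(\tau-\tau_1)+(\tau^{p-1}-\tau_2)\ge c\big[(1-\tau_1)^2+(1-\tau_2)^2\big].
\]
Thus, with no ellipticity assumption on $H$,
\[
\mathcal E\ge c\big[(\partial_rz)^2+((W-V)\cdot\nabla r)^2\big]\qquad\text{in }\{r_0\le r\le R\}.
\]
Test \eqref{WV} with $\zeta(r)^2/(z+\sigma)$, where $\sigma>0$ and the cutoff $\zeta$ equals $1$ for $r\le R-1$ and $0$ for $r\ge R$. We find
\[
\int\frac{\zeta^2\mathcal E}{(z+\sigma)^2}\le2\int\frac{\zeta\zeta'\,(W-V)\cdot\nabla r}{z+\sigma}\le C\Big(\int\frac{\zeta^2\mathcal E}{(z+\sigma)^2}\Big)^{1/2}.
\]
Hence $\int_{B_{R-1}(x_0)}|\partial_r\log(z+\sigma)|^2\le C$, uniformly in $\sigma$. By monotone convergence, along almost every segment from $x_0$ into $\Omega$, the function $\partial_rz/z$ is locally square integrable over the part where $z>0$. As $z$ vanishes on the initial part of the segment, it vanishes on all of it. So $u=U$.

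\noindent\emph{Step 4. Conclusion.}
Now $\theta=1$ and $Y\cdot\nabla r=r$ a.e. Testing \eqref{Y} with radial functions gives $-\int r\varphi'(r)=n\int\varphi(r)$. This means that $r^{-n}\mu(B_r(x_0))$ is constant.
\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{main}}]
Since $\kappa=\alpha^{1-p}/n$, the formula in Theorem \ref{sym} is $u=U_{\lambda,x_0}$ for some $\lambda>0$. Let $T_s(x)=x_0+s(x-x_0)$ with $0<s<1$. By convexity and \eqref{conc},
\[
\mu(B_{sR}(x_0))\ge\mu\big(T_s(B_R(x_0))\big)\ge s^n\mu(B_R(x_0)).
\]
By Theorem \ref{sym} both inequalities are equalities, for all $s$ and $R$. The first equality gives $T_s\Omega=\Omega$, and the second gives $w\circ T_s=s^{n-N}w$. So $x_0$ is a vertex. The converse was observed after \eqref{BG}.
\end{proof}

\end{document}
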